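\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tX}{\tilde{X}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\dbl}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Spec}{Spec}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
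\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Gromov--Witten Invariants of Weighted Blow-Ups of Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a closed formula for the Gromov--Witten invariants of any weighted blow-up of a projective orbifold $X$ in a smooth centre $Z$. Ordinary blow-ups and root stacks are special cases. The formula holds in every genus and degree, requires no positivity, and is an identity between virtual cycles. It is a sum over graphs whose vertices carry the virtual classes of $X$ and $Z$, with coefficients that come from a single hypergeometric equation. This extends the blow-up theorem of Coates--Lutz--Shafi. We deduce that orbifold quantum cohomology decomposes under weighted blow-ups.
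\end{abstract}
\maketitle

\section{Introduction}

Blowing up is the basic operation of birational geometry, and one would like to know exactly what it does to the curve counts of Gromov--Witten theory. Coates, Lutz and Shafi~\cite{CLS} answered this in genus zero, for a smooth projective variety blown up in a complete intersection of convex line bundles. When the blow-up is Fano they obtained its one-point invariants in closed form. In this paper we give a closed formula with none of these restrictions, for a much larger class of operations. The ambient space may be any \emph{orbifold}, by which we mean a smooth complex Deligne--Mumford stack with projective coarse moduli space, and the blow-up may have arbitrary weights. This includes root constructions, and so covers every step in the weak factorisation of birational maps of orbifolds~\cite{BR}.

Let $i\colon Z\to X$ be a smooth connected closed substack of codimension $r\ge1$ in a connected orbifold. Let $\pi\colon\tX\to X$ be a stack-theoretic weighted blow-up along $Z$ with weights $w_1,\dots,w_r$, and let $h$ be minus the class of the exceptional divisor. Put
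\[
\varrho=w_1+\dots+w_r-1,\qquad c=\textstyle\prod_j w_j^{w_j}.
\]
We assume that $\varrho\ge1$, since otherwise $\tX=X$. If $r\ge2$ put $u=0$. If $r=1$, so that $\tX$ is a root stack, put $u=q^{1/w_1}\one_{1/w_1}$, where $\one_{1/w_1}$ is the class of the sector of age $1/w_1$ over the identity sector of $X$. The classes that we compute are
\begin{equation}\label{Omega}
\Omega_{g,n,\beta}(\gamma_1,\dots,\gamma_n)=\sum_{\pi_*d=\beta}\sum_{m\ge0}\frac{q^{h\cdot d}}{m!}\,
\st_*\Big(\prod_{k=1}^n\ev_k^*\gamma_k\prod_{k=n+1}^{n+m}\ev_k^*u\cap[\Mbar_{g,n+m}(\tX,d)]^{\vir}\Big)
\end{equation}
in the Chow group of $\Mbar_{g,n}(X,\beta)$. Here $\st$ is stabilisation, the $\gamma_k$ are classes on the inertia stack $I\tX$, and curve classes are taken in rational homology. Each power of $q$ comes from a single pair $(d,m)$. We call $(g,n,\beta)$ \emph{stable} if $n\ge1$ and either $\beta\ne0$ or $2g-2+n>0$.

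The answer is governed by the hypergeometric equation
\begin{equation}\label{ODE}
\big(P(D)+qD\big)\phi=0,\qquad D=zq\frac{d}{dq},\qquad
P(D)=\prod_{j=1}^r\prod_{b=0}^{w_j-1}\big(w_jD+\delta_j-(a_j+b)z\big),
\end{equation}
where $\delta_j$ and $a_j$ are the Chern roots and ages, on $IZ$, of the normal bundle $N$. The formal solutions $\phi_\alpha$ at $q=\infty$ are indexed by the roots $\alpha$ of $c\alpha^{\varrho+1}+q\alpha$. Set $F_0=X$, and $F_\xi=Z$ for each of the $\varrho$ non-zero roots $\xi$. In Definition~\ref{def Phi} we arrange the derivatives of $\phi_\alpha$ into an explicit correspondence $\Phi_\alpha$ from $I\tX$ to $IF_\alpha$. For $f\in z^{-1}A^\bullet(F_\alpha)[[z]]$, let $\kappa(f)$ be the class on $\Mbar_{g,n}(F_\alpha,d)$ obtained by pushing $\psi_{n+1}\ev_{n+1}^*f(-\psi_{n+1})$ forward from the universal curve.

\begin{theorem}[see Definition~\ref{def Phi} and \S\ref{formalism} for details]\label{main}
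On the identity sector, $\log\phi_\alpha=\tau_\alpha/z+O(z^0)$ for a class $\tau_\alpha$ on $F_\alpha$. The correspondences
\[
A_\alpha(z)=e^{-\tau_\alpha/z}\Phi_\alpha,\qquad
B_{\alpha\alpha'}(z,z')=\frac{A_\alpha(z)A_{\alpha'}(z')^t-\delta_{\alpha\alpha'}}{z+z'}
\]
are power series in $z$ and $z'$. For every stable $(g,n,\beta)$, the class $\Omega_{g,n,\beta}(\gamma_1,\dots,\gamma_n)$ equals
\[
\sum_\Gamma\frac{1}{|\Aut\Gamma|}\,\mathrm{gl}_{\Gamma*}\Big(
\prod_{\text{legs }k}A_{\alpha}(-\psi_k)\gamma_k
\prod_{\text{edges}}B_{\alpha\alpha'}(-\psi,-\psi')
\prod_{\text{vertices }v}e^{-\kappa(\log\phi_{\alpha})}\cap[\Mbar_{g_v,n_v}(F_{\alpha},d_v)]^{\vir}\Big).
\]
The sum is over connected stable graphs of genus $g$ and total degree $\beta$ with $n$ legs, in which each vertex has a colour $\alpha$, a genus $g_v$ and a degree $d_v\in H_2(F_\alpha)$. Legs and edges use the colours of their vertices, and $\mathrm{gl}_\Gamma$ is the gluing morphism.
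\end{theorem}

\noindent The sum is finite, and there is no mirror map to invert. It determines all descendant invariants of $\tX$, with arbitrary insertions: see Remark~\ref{all invariants}. In genus zero it has the following consequence.

\begin{theorem}[see Corollary~\ref{QH}]\label{intro QH}
After an invertible formal change of variables, the big orbifold quantum cohomology algebra of $\tX$ is the direct sum of that of $X$ and $\varrho$ copies of that of $Z$.
\end{theorem}

We prove Theorem~\ref{main} in three steps. First we construct an orbifold $W$, Fano over $X$, with a $\CC^\times$-action whose fixed components are copies of $X$, $Z$ and $\tX$. Localization exhibits the theories of these components as summands of the theory of $W$. Next, since the theory of $W$ is polynomial in the Novikov variable, the summands belonging to $X$ and $Z$ remain summands after analytic continuation. Along suitable paths they end up inside the summand belonging to $\tX$. Finally, a scaling limit removes the normal bundles of the fixed loci. A reader who only wants to use the formula needs \S\ref{blowups} and the examples in \S\ref{examples}.

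\subsection*{Connection to Earlier Work}
The argument in~\cite{CLS} embeds the blow-up in a Grassmann bundle and uses the Abelian/non-Abelian Correspondence. Ciocan-Fontanine and Koto~\cite{CK} have since proved a mirror theorem for non-split flag bundles. Iritani~\cite{Ir23} proved Theorem~\ref{intro QH}, at the level of quantum $D$-modules, for ordinary blow-ups of varieties. Our $\Phi_\alpha$ are counterparts of his Fourier transforms. Discrepant transformations of toric orbifolds were studied through asymptotic expansions by Acosta--Shoemaker~\cite{AS} and Iritani~\cite{Ir20}. We do not address the compatibility with integral structures conjectured in~\cite{Ir20}. A genus-zero blow-up formula for orbifolds is used as a hypothesis in~\cite{CKK}.

In higher genus there are recursive reconstruction theorems, due to Maulik--Pandharipande~\cite{MP} and Fan~\cite{Fan} for varieties and to Chen--Du--Wang~\cite{CDW} for weighted blow-ups. Push-forward formulas for genus-zero virtual cycles, in special degrees and under positivity assumptions, were proved by Lai~\cite{Lai} and Lee--Yun~\cite{LY}; compare Corollary~\ref{pushforward}.

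Several ingredients of the proof are borrowed. The graph sums are Givental's~\cite{Giv01}, in the form used in~\cite{PPZ,JPPZ}. Theorem~\ref{localization} is a relative, cycle-valued version of the localization formula in~\cite{Giv01,CGT}. The space $W$ is a variant of the master space in~\cite{Ir23}, and making it Fano by adding coordinates is in the spirit of~\cite{CGL}. Continuation between the spectral branches of a master space was used in~\cite{OAI} to transport Virasoro constraints to projective bundles.

\section{Weighted Blow-Ups}\label{blowups}

\subsection{Correspondences}
Chow groups have complex coefficients, and we identify the Chow groups of a gerbe and of its base by push-forward. For orbifolds $Y$ and $Y'$ over $X$, put
\[
\Hom(Y,Y')=A_\bullet(IY\times_{IX}IY').
\]
We compose by refined intersection in the middle factor. The transpose $A^t$ exchanges the factors and inverts the automorphisms. Thus $\Hom(X,Y)=A^\bullet(IY)$, while $\Hom(X,Z)$, $\Hom(Z,X)$ and $\Hom(Z,Z)$ are all copies of $A^\bullet(IZ)$, generated by $i^*$, $i_*$ and the identity.

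We fix a sufficiently divisible integer $\ell$. Our classes will be Laurent series in $q^{1/\ell}$, and sometimes also polynomials in $\log q$.

\subsection{Notation}
A weighted centre~\cite{QR} is a filtration of $\mathcal O_X$ by ideals $\cI_k$ of the following form. \'Etale locally there are equations $s_1,\dots,s_r$ for $Z$ such that $\cI_k$ is generated by the monomials of degree at least $k$, where $\deg s_j=w_j$. The stack $\cM=\Spec_X\bigoplus_{k\in\ZZ}\cI_kt^{-k}$ is smooth, with local coordinates that include $t$ and $s_j'=s_j/t^{w_j}$. The group $\CC^\times$ acts on these with weights $-1$ and $w_j$, and
\[
\tX=\big[(\cM\setminus\{s'=0\})/\CC^\times\big].
\]
The exceptional divisor is $\{t=0\}$, and $c_1(\tX)=\pi^*c_1(X)+\varrho h$.

On a component of $IZ$, the canonical automorphism acts on the associated graded bundle of $N$. We choose the Chern roots $\delta_j$ so that the $j$th has weight $w_j$ and eigenvalue $e^{2\pi\sqrt{-1}a_j}$, with $0\le a_j<1$. For $f\in\QQ$ put
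\[
P_f(x)=\prod_{j:\,w_jf-a_j\in\ZZ}(w_jx+\delta_j),\qquad r_f=\deg P_f .
\]
Then $P(D)=\prod_{0\le f<1}P_f(D-fz)$, and $e_N:=P_0(0)$ is the Euler class of the normal bundle of $IZ$ in $IX$.

An automorphism of a point of $\tX$ consists of an automorphism in $X$ and an element $e^{-2\pi\sqrt{-1}f}$ of $\CC^\times$. The part of $I\tX$ over $IZ$ is therefore a disjoint union of weighted projective fibrations $E_f\to IZ$, for $f\in\QQ/\ZZ$, of fibre dimension $r_f-1$. For $f\notin\ZZ$ these are open and closed in $I\tX$. What remains is the weighted blow-up $\tX_0$ of $IX$ along $IZ$, with exceptional divisor $E_0$. Let $\one_f$ be $[E_f]$ if $f\notin\ZZ$ and $[\tX_0]$ if $f\in\ZZ$. We call a component of $IZ$ \emph{internal} if $r_0=0$. It is then a component of $IX$, and $\tX_0$ is empty over it.

On each component of $IZ$ there are $\varrho+1$ pairs $(f,j)$ with $0\le f<1$ and $0\le j<r_f$. Number them $k=0,\dots,\varrho$ in lexicographic order, and put
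\[
\theta_k(D)=(D-fz)^j\prod_{0\le f'<f}P_{f'}(D-f'z),\qquad T_k=q^fh^j\one_f .
\]
The operator $\theta_k$ has order $k$. We regard $T_0$ as an element of $\Hom(X,\tX)$, equal to $\one_0$ away from the internal components. For $k\ge1$ we regard $T_k$ as an element of $\Hom(Z,\tX)$, reading $h^j\one_0$ as $-h^{j-1}[E_0]$. We make one correction. On an internal component, let $f_-$ and $f_+$ be the least and greatest $f$ that occur, and let $c_+$ be the leading coefficient of $P_{f_+}$. There we add
\begin{equation}\label{correction}
-\frac{f_-}{c_+(1+f_--f_+)}\,q\,T_0
\end{equation}
to $T_\varrho$.

\begin{lemma}[cf.~\cite{AO}]\label{basis}
The correspondence $(T_0,\dots,T_\varrho)$ is an isomorphism from $X\sqcup Z\sqcup\dots\sqcup Z$ to $\tX$.
\end{lemma}

\begin{proof}
The powers of $q$ and the correction \eqref{correction} are an invertible change of basis, so we omit them. The stack $E_f$ is the $\CC^\times$-quotient of the complement of the zero section in an iterated affine bundle, and the zero section has equivariant class $P_f(h)$. Hence the projective bundle formula holds for $E_f$ after any base change. By Manin's identity principle this deals with $f\ne0$.

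Now let $T$ consist of the $T_k$ that map to $\tX_0$. The refined pull-back of $[IZ]$ to the analogue of $\cM$ for $IX$ has the form $[s'=0]+\gamma\cap[t=0]$. Restricting to $s'=t=0$ gives $P_0(0)=P_0(h)-h\gamma$ in $A^\bullet(IZ)[h]$. So
\[
T_0\,i_*=\frac{P_0(h)-P_0(0)}{h}\,[E_0],
\]
and every $h^j[E_0]$ factors through $T$. The matrix $T^tT$ is invertible: it has a block equal to $1$ and an anti-triangular block with non-zero constants on the anti-diagonal. The idempotent $1-T(T^tT)^{-1}T^t$ vanishes away from $Z$, so it is supported on $E_0\times_{IZ}E_0$. It therefore factors through $T$, and is zero.
\end{proof}

In particular, the endomorphism algebra of a disjoint union of copies of $X$, $Z$ and $\tX$ is finite-dimensional modulo a nilpotent ideal.

\subsection{The hypergeometric solutions}
One solution of \eqref{ODE} is
\[
\phi=\sum_{k\ge0}\frac{\prod_{l=0}^{k-1}P(-lz)}{k!\,(zq)^k}.
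\]
As polynomials in the $\delta_j$, the coefficients of $\phi-1$ and of $\theta_k\phi$ for $k\ge1$ are divisible by $e_N$. For each $\xi$ with $c\xi^\varrho=-q$ there is also a unique formal solution
\begin{equation}\label{phi xi}
\phi_\xi=\frac{e^{\varrho\xi/z}}{\sqrt{-\varrho}}\prod_{j=1}^r(w_j\xi)^{a_j-\frac12-\delta_j/z}\Big(1+\sum_{k\ge1}c_k\xi^{-k}\Big),\qquad c_k\in A^\bullet(IZ)[z,z^{-1}].
\end{equation}
Indeed, $P(D)+qD$ multiplies the $k$th term by a polynomial in $\xi$ with top term $-ckz\,\xi^\varrho$, so the $c_k$ are found recursively.

\begin{definition}\label{def Phi}
Put $\phi_0=1+i_*\big((\phi-1)/e_N\big)$. Define $\Phi_\alpha$, a correspondence from $\tX$ to $F_\alpha$, by
\[
\Phi_0T_0=\phi_0,\qquad \Phi_0T_k=i_*\circ(\theta_k\phi/e_N)\quad(k\ge1),\qquad \Phi_\xi T_k=\theta_k\phi_\xi\quad(k\ge0).
\]
\end{definition}

\begin{remark}\label{branches}
We have $\kappa(1/z)=0$ and $\kappa(1)=2g-2+n$, and $\kappa(\delta/z)=-\delta\cdot d$ for a divisor $\delta$. So the graph sum in Theorem~\ref{main} is unchanged if $\Phi_\alpha$ changes sign. It is also independent of the branch of $\log\xi$, since $c_1(N)\cdot d$ is congruent modulo $\ZZ$ to the sum of the ages of $N$ at the markings.
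\end{remark}

\section{Givental's Formalism over a Base}\label{formalism}

We write $\Mbar_{g,n}(Y,d)$ for the stack of twisted stable maps with sections of the marked gerbes. Its virtual class is normalised to push forward to that of~\cite{AGV}, and $\psi$-classes come from the coarse curve. With these conventions the splitting axiom involves the diagonal of $IY$ and no further factors~\cite{AGV,Tseng}. A morphism $Y\to X$, representable or not, induces stabilisation maps~\cite{AV}.

\subsection{Theories and their summands}

\begin{definition}
A \emph{theory} $\Theta$ on an orbifold $Y$ over $X$ consists of $S_n$-invariant classes
\[
\Theta_{g,n,\beta}\in A_\bullet\big(\Mbar_{g,n}(X,\beta)\times_{(IX)^n}(IY)^n\big)
\]
for all stable $(g,n,\beta)$, together with a \emph{unit} $\one\in A^\bullet(IY)$ lying over the identity sector of $X$. We impose no axioms. We also allow $Y$ to be the formal image of a symmetric idempotent correspondence.
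\end{definition}

By intersecting in $IY$ we can insert a class or a correspondence at a marking, and we can glue two markings by means of a correspondence. \emph{A series in $z$ is always inserted with $z=-\psi$.} Let $\bs\in zA^\bullet(IY)[[z]]$ lie over the identity sector of $X$. The \emph{translate} of $\Theta$ by $\bs$ is obtained by inserting $\bs$ at $m$ extra markings, forgetting them, dividing by $m!$, and summing over $m$. The sum is finite for dimension reasons if $z^2$ divides $\bs$, and it converges if a positive power of $q$ divides $\bs$. We will use the following observation repeatedly.

\begin{itemize}
\item[$(\dagger)$] A rational curve of degree zero with $m$ extra markings and at most two other special points has fewer than $m$ moduli, so the $m$ factors of $\psi$ kill its contribution.
\end{itemize}

\noindent Thus translation commutes with multiplication by $\psi$-classes, and successive translations add.

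Write $A^\dagger(z)=A(-z)^t$, and call $A\in\Hom(Y',Y)[[z]]$ \emph{unitary} if $A^\dagger=A^{-1}$.

\begin{definition}\label{action}
Let $A$ be unitary and let $\Theta$ be a theory on $Y$. Put
\[
\one'=A(0)^{-1}\one,\qquad \bs_A=z(A\one'-\one),\qquad B_A=\frac{A(z)A(z')^t-1}{z+z'} .
\]
The theory $A^*\Theta$ on $Y'$ has unit $\one'$. It is the sum over stable graphs, weighted by $1/|\Aut|$, with $A$ on the legs, $B_A$ on the edges, and the translate of $\Theta$ by $\bs_A$ at the vertices.
\end{definition}

\begin{lemma}[cf.~{\cite[\S2]{PPZ}}]\label{composition}
We have $A_2^*(A_1^*\Theta)=(A_1A_2)^*\Theta$.
\end{lemma}

\begin{proof}
Substituting one graph sum into the other gives a sum over graphs with two kinds of edges and two kinds of extra markings. By $(\dagger)$, only graphs that stay stable when the extra markings are forgotten contribute. The two kinds combine, because $B_{A_1A_2}=B_{A_1}+A_1(z)B_{A_2}A_1(z')^t$ and $\bs_{A_1A_2}=\bs_{A_1}+A_1\bs_{A_2}$.
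\end{proof}

Suppose only that $AA^\dagger=1$. Put $\Pi=1-A^\dagger A$ and $\Pi_0=\Pi(0)$. Then
\begin{equation}\label{complement}
A^\perp=(\Pi_0\Pi\Pi_0)^{-1/2}\,\Pi_0\Pi
\end{equation}
maps to the image of $\Pi_0$, and $(A,A^\perp)$ is unitary. The square root here is the binomial series about $\Pi_0$.

\begin{definition}
We say that $\Theta$ is a \emph{summand of $\Omega$ via $A$} if $\Omega=(A,A^\perp)^*(\Theta\oplus\Theta')$ for some theory $\Theta'$.
\end{definition}

\noindent By Lemma~\ref{composition}, any other unitary completion of $A$ gives the same notion. The condition says that those components of $((A,A^\perp)^{-1})^*\Omega$ with at least one marking in the target of $A$ agree with $\Theta\oplus0$. By \eqref{complement}, this is a family of polynomial identities in the coefficients of $A$, $\Omega$ and $\Theta$.

\begin{lemma}\label{summands}
\begin{enumerate}
\item Suppose that $\Omega=(A_1,A_2)^*(\Theta_1\oplus\Theta_2)$, that $\Theta$ is a summand of $\Omega$ via $A$, and that $AA_2^\dagger=0$. Then $\Theta$ is a summand of $\Theta_1$ via $C=AA_1^\dagger$.
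\item If $A=(A_\alpha)$ is unitary and each $\Theta_\alpha$ is a summand of $\Omega$ via $A_\alpha$, then $\Omega=A^*\bigoplus_\alpha\Theta_\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $A=CA_1$ and use the completion $(CA_1,C^\perp A_1,A_2)$. For (2), note that $A$ is a completion of every $A_\alpha$, and that every component of a theory has at least one marking.
\end{proof}

Let $F$ be $X$ or $Z$, let $\tau\in A^\bullet(F)$, and let $v\in A^\bullet(F)[[z]]$ be invertible. Define a theory on $F$, with unit $v(0)$, by
\[
\cE(e^{\tau/z}v)=\sum_d e^{-\kappa(\tau/z+\log v)}\cap[\Mbar_{g,n}(F,d)]^{\vir}.
\]

\begin{lemma}\label{kappa}
Inserting $\tau$ at any number of forgotten markings turns $\cE(1)$ into $\cE(e^{\tau/z})$. The translate of $\cE(e^{\tau/z}v)$ by $z(v'-v)$, when defined, has the same classes as $\cE(e^{\tau/z}v')$.
\end{lemma}

\begin{proof}
The first statement holds because $\kappa(\tau/z)$ pulls back under forgetful maps. For the second, rescale $v$ and $v'$ so that $v(0)$ has scalar part $1$. Since translations add, we may then take $v=1$. The usual formula for pushing forward $\psi$-classes sends $\prod_{k=1}^m\psi_k(1-v(-\psi_k))$ to $\sum_{\sigma\in S_m}\prod_C\kappa\big((1-v)^{|C|}\big)$, where $C$ runs over the cycles of $\sigma$. Applying this to $v'$ and summing over $m$ gives $e^{-\kappa(\log v')}$.
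\end{proof}

\subsection{Descendants}
Let $H$ be a divisor class on $Y$ that is ample over $X$. Let $\bt\in A^\bullet(IY)[[z]]$ lie over the identity sector of $X$ and vanish at $q=0$. Define $\dbl{f_1,\dots,f_n}^{\bt}_{g,n,\beta}$ as in \eqref{Omega}, with $H$, $f_k$ and $\bt$ in place of $h$, $\gamma_k$ and $u$, using the $\psi$-classes \emph{of $Y$}. A bullet denotes a marking at which we retain the factor $IY$. When $\bt=u$ is independent of $z$, these classes form a theory $\Omega^Y_u$.

The unstable type $(0,1,0)$ gives a class over the identity sector of $X$, and the type $(0,2,0)$ gives a correspondence. Taking the first marking as the input, put
\[
L_u(z)=1+\dbl{\bullet,\tfrac{\bullet}{z-\psi}}^u_{0,2,0}.
\]
We write $[\,\cdot\,]_+$ for the part with non-negative powers of $z$.

\begin{lemma}\label{descendants}
\begin{enumerate}
\item We have $L_u^\dagger=L_u^{-1}$, $L_u\one=\one+u/z+O(z^{-2})$, and
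\[
\tfrac1{z+z'}+\dbl{\tfrac\bullet{z-\psi},\tfrac\bullet{z'-\psi}}^u_{0,2,0}=\frac{L_u(z)L_u(z')^t}{z+z'},\qquad
f+\dbl{f,\tfrac\bullet{z-\psi}}^u_{0,2,0}=L_u[L_u^{-1}f]_+ .
\]
\item We have $DL_u=L_uU-HL_u$, where $U$ is symmetric, is independent of $z$, and equals $H$ at $q=0$.
\item Given $\bt$, there is a unique $u$ vanishing at $q=0$ such that $z$ divides $\bs=[L_u^{-1}(\bt-u)]_+$. For stable types, $\dbl{f_1,\dots,f_n}^\bt$ is obtained by inserting the $[L_u^{-1}f_k]_+$ into the translate of $\Omega^Y_u$ by $\bs$. For type $(0,2,0)$, the brackets at $\bt$ and at $u$ agree.
\end{enumerate}
\end{lemma}

\begin{proof}
The standard proofs~\cite{Giv04,CG} use only identities between virtual cycles, so they apply over $X$. By WDVV with two unit insertions and the String Equation, the three-point class $\dbl{\frac\bullet{z-\psi},\frac\bullet{z'-\psi},\one}$ is $L_u(z)L_u(z')^t/zz'$. Applying the String Equation again gives the first displayed formula, and hence unitarity. The second is the first, read with $f=\gamma/(z'+z)$. Part (2) follows from the Divisor Equation and the Topological Recursion Relation, with $U=\dbl{\bullet,H\one+q\frac{du}{dq},\bullet}^u_{0,3,0}$.

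For (3), solve for $u$ order by order in $q$. The class $\psi_k$ differs from the pull-back of $\psi_k$ on $\Mbar_{g,n}(X,\beta)$ by the virtual divisor on which the $k$th marking lies on a tail of type $(0,2,0)$. Applying this repeatedly proves the claim for $\bt=u$. In general, expand in powers of $\bt-u$, treat these insertions as further markings, and use $(\dagger)$. For type $(0,2,0)$, $(\dagger)$ kills every term with a further marking.
\end{proof}

The lemma holds equally for equivariant and twisted virtual classes, which satisfy the same axioms.

\section{Localization}

Let $W$ be an orbifold over $X$ with a $\CC^\times$-action over $X$ that is trivial on the fixed locus $W^{\CC^\times}$. Let $H$ be an equivariant divisor class, ample over $X$. We use equivariant Chow groups with the equivariant parameter set to $1$.

For a fixed component $F$, put $\eta_F=\prod_j\nu_j^{\alpha_j-1/2}\in A^\bullet(IF)$, where $\nu_j$ and $\alpha_j$ are the equivariant Chern roots and ages of the normal bundle $N_F$. We use the principal branch of the logarithm. The product $\eta_F\eta_F^t$ is the inverse of the Euler class of $IF$ in $IW$. So by the localization theorem, the map $\iota$ which restricts to each $F$ and multiplies by $\eta_F$ satisfies $\iota^t=\iota^{-1}$. We give $F$ the twisted virtual classes
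\begin{equation}\label{twisted}
\frac{\prod_k\ev_k^*\eta_F^{-1}}{e(R\pi_*f^*N_F)}\cap[\Mbar_{g,n}(F,d)]^{\vir}.
\end{equation}
These split along the usual diagonal and have unit $\eta_F=\iota1$. Write $\Omega^W$, $L^W$ and $U_W$ for the objects of \S\ref{formalism} attached to $W$ with $u=0$. The coefficients of $L^W$ are rational functions of $z$, and we now expand them at $z=0$.

\begin{theorem}\label{localization}
Put $\bt=[z\iota L^W1]_+-z\iota1$. Let $u$, $\bs$ and $L_u$ be given by Lemma~\ref{descendants} for the twisted classes on $W^{\CC^\times}$. Then
\[
A=(A_F)_F=L_u^{-1}\iota L^W
\]
is a unitary power series in $z$, and $DA_F=A_FU_W-U_FA_F$. Moreover $\Omega^W=A^*\bigoplus_F\Theta_F$, where $\Theta_F$ is the translate of $\Omega^F_u$ by the linear term of $\bs$ and has unit $A_F(0)1$.
\end{theorem}

\begin{proof}
We apply virtual localization~\cite{GP}. Call a component of a fixed stable map \emph{moving} if it does not map into $W^{\CC^\times}$. A moving component covers an orbit closure and has at most two special points, so stabilisation over $X$ contracts it. Call a marking \emph{bare} if it lies on a moving component. The class $\psi$ has non-zero weight at a bare marking and is nilpotent at any other.

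A node between a moving and a non-moving component has non-zero smoothing weight, so it persists throughout the fixed locus. By the splitting axiom, the localization contribution factorises at such a node, with the factor $1/(-\psi-\psi')$. We will cut only at nodes of this kind, so we need no description of the moving parts.

Define the following power series, using fixed loci of genus zero and degree zero over $X$:
\begin{itemize}
\item $\bt'(z)$ is the contribution to $\iota\langle\frac\bullet{z-\psi}\rangle$ of loci where the marking is bare;
\item $\mathbf l(z)-\iota$ is the contribution to $\iota\langle\bullet,\frac\bullet{z-\psi}\rangle$ of loci where the second marking is bare;
\item $\mathbf e(z,z')$ is the contribution to $\iota\langle\frac\bullet{z-\psi},\frac\bullet{z'-\psi}\rangle\iota^t$ of loci where both markings are bare.
\end{itemize}
By the String Equation $zL^W1=z+\langle\frac\bullet{z-\psi}\rangle$. A marking that is not bare contributes only negative powers of $z$, so $\bt'=\bt$.

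Now take a fixed map of stable type. Its \emph{vertices} are the maximal connected subcurves that map into $W^{\CC^\times}$ and are not wholly contracted by stabilisation over $X$. Each connected component of the rest of the curve contracts to an unmarked smooth point, a marking, or a node. These three cases contribute $\bt$, $\mathbf l$ and $\mathbf e$. Hence $\Omega^W$ is a sum over stable graphs with $\dbl{\cdots}^\bt$ at the vertices, $\mathbf l$ on the legs and $\mathbf e$ on the edges. By Lemma~\ref{descendants}(3), we may instead put the translate of $\Omega_u^F$ by $\bs$ at the vertices and use
\[
A'=[L_u^{-1}\mathbf l]_+,\qquad B=\big[L_u(z)^{-1}\,\mathbf e\,(L_u(z')^t)^{-1}\big]_{++}
\]
on the legs and edges.

To identify these, decompose the two-point functions of $W$ in the same way. A marking that is not bare lies on a maximal subcurve mapping into $W^{\CC^\times}$, and we cut out this subcurve. In the second formula below, the first term on the right accounts for the loci where both markings lie on the same such subcurve. Using Lemma~\ref{descendants}(1) and (3), we find
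\[
\iota L^W=L_uA',\qquad
\frac{\iota L^W(z)L^W(z')^t\iota^t}{z+z'}=\frac{L_u(z)L_u(z')^t}{z+z'}+L_u(z)BL_u(z')^t .
\]
So $A'=A$ and $B=B_A$. Finally, $zA1=[L_u^{-1}(z\iota1+\bt)]_+=z\iota1+\bs$, so $\bs_A$ is $\bs$ minus its linear term. Unitarity and the differential equation follow from Lemma~\ref{descendants}.
\end{proof}

\begin{corollary}\label{elementary}
Suppose that $F$ maps isomorphically to $X$ or to $Z$. Write $\nu_j=\omega_j+\bar\nu_j$ with $\omega_j$ scalar, and put
\[
\tau_F=H\log q+u/\eta_F-\textstyle\sum_j\bar\nu_j\log\omega_j .
\]
Then $U_F=q\,d\tau_F/dq$, and $e^{\tau_F/z}A_F=q^{H/z}\prod_j\omega_j^{-\bar\nu_j/z}\,\iota_FL^W$. Moreover $\Theta_F$ is obtained from $\cE\big(e^{\tau_F/z}A_F(0)1\big)$ by capping each virtual class with a class of the form $1+(\text{positive codimension})$ that does not depend on $q$.
\end{corollary}

\begin{proof}
No curve in $F$ is contracted in $X$, so $L_u=\exp(u/\eta_Fz)$. By Riemann--Roch, the scalar part of the twisting class in \eqref{twisted} is $\prod_j\omega_j^{g-1+n/2-\bar\nu_j\cdot d}$. Now apply Lemma~\ref{kappa} with $v'=A_F(0)1/\eta_F$. The factor $e^{\kappa(\log\eta_F)}$ cancels the powers $\omega_j^{g-1+n/2}$.
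\end{proof}

\section{The Main Geometric Construction}

\subsection{The master space}
Let $y_0,\dots,y_{2\varrho+1}$ be coordinates on $\PP^{2\varrho+1}$. Put $\lambda_0=0$ and $\lambda_j=2j-1$ for $j\ge1$. Let $\CC^\times$ act so that $\{y_j=0\}$ has equivariant class $p-\lambda_j$, and put
\[
G(y)=\textstyle\prod_j(y-\lambda_j),\qquad\mu=G'(1).
\]
Let $W$ be the weighted blow-up of $X\times\PP^{2\varrho+1}$ along $Z\times\{y_0=0\}$ with weights $(w_1,\dots,w_r,1)$. We again write $h$ for minus the exceptional divisor, and we set $H=h+2(p-1)$. Let $\nu\in\Hom(X,W)$ be the class $\one_0$ for this blow-up. Over the identity sector, $\nu=1$.

The fixed locus has one component over the $0$th coordinate point and two over each of the others:
\[
\begin{array}{c|c|l}
F&H|_F&\text{equivariant Chern roots of }N_F\\\hline
X&-2&-\lambda_k\quad(k\ne0)\\
Z_j&\lambda_j-2&\delta_l-w_l\lambda_j\quad(1\le l\le r),\qquad\lambda_j-\lambda_k\quad(k\ne j)\\
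\tX_j&h+2(\lambda_j-1)&h+\lambda_j,\qquad\lambda_j-\lambda_k\quad(k\ne0,j)
\end{array}
\]
The scalar parts of the $H|_F$ are distinct, and only that of $\tX_1$ is zero.

The class $p$ is nef. So everything above remains valid if we weight curves of class $d$ by $\varepsilon^{p\cdot d}$, where $\varepsilon$ is $0$ or $1$. We will use both values.

\begin{lemma}\label{polynomial}
The class $H$ is ample over $X$. The correspondence $U_W$ and each $\Omega^W_{g,n,\beta}$ are Laurent polynomials in $q^{1/\ell}$.
\end{lemma}

\begin{proof}
Locally on $X$, the sections $y_0/t$ and $s_j'y_k^{w_j}$ of multiples of $h+p$ have no common zero. So $h+p$ is nef over $X$. Since $h+Mp$ is ample over $X$ for large $M$, so is $H$. Thus $H\cdot d$ is bounded below once $\beta$ is fixed. Non-equivariantly, $c_1(W)=c_1(X)+(\varrho+1)H$. So for large $H\cdot d$ the virtual dimension exceeds the dimension of the stack to which we push forward, and the equivariant push-forward vanishes.
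\end{proof}

\subsection{Curves contracted in $X$}
For $e\in\QQ$ write
\[
[x]_e=\prod_{b\le e}(x+bz)\Big/\prod_{b\le0}(x+bz),
\]
where $b$ runs over $e+\ZZ$. We use the following consequence of the toric mirror theorem.

\begin{theorem}[\cite{CCIT}]\label{toric}
Let $Y$ be a toric Deligne--Mumford stack with semi-projective coarse space, presented as a GIT quotient of a vector space whose coordinates have equivariant classes $x_j$. For a sector $\sigma$ that acts on the coordinates with ages $\alpha_j$, put
\[
I_\sigma=\sum_dq^{H\cdot d}\prod_j[x_j]_{x_j\cdot d-\alpha_j}^{-1}\,\one_{\sigma,d}.
\]
Here $d$ runs over rational cocharacters in the cone dual to the GIT chamber, and $\one_{\sigma,d}$ is the class of the sector, possibly empty, of $\sigma e^{-2\pi\sqrt{-1}d}$. If $I_1=1+u/z+O(z^{-2})$, then $L_u^{-1}I_\sigma$ has no negative powers of $z$ when expanded at $z=\infty$.
\end{theorem}

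\noindent Indeed, $zI_1$ is a point of Givental's cone, $I_\sigma$ is a derivative of the extended $I$-function at that point, and the tangent space there is the image under $L_u$ of the polynomials in $z$.

From now on $u$ is as in \eqref{Omega}, and $L$ and $U$ are the operators attached to $(\tX,h,u)$. Put $\nabla=D+U$, and define
\[
I=q^{h/z}\sum_{e\ge0}q^eI_e,\qquad
I_e=\frac{\prod_{l\in\ZZ,\,0<l\le e}\big((l-e)z-h\big)}{\prod_{0\le f<e}P_f\big(h+(e-f)z\big)}\,\one_e .
\]
We read $-h\one_0$ as $[E_0]$, and in formulas on $X$ we read a factor $e_N$ as $i_*$.

Let $\theta=\bar\theta(D)D+\theta(0)$ be an operator whose constant term is divisible by $e_N$. Put
\[
\theta\cdot T_0=\bar\theta(\nabla)T'+T_0\,i_*\circ(\theta(0)/e_N),
\]
where $T'\in\Hom(Z,\tX)[z]$ is defined by the requirement that $\theta_1\cdot T_0=T_1$.

\begin{proposition}\label{fibrewise}
On $\tX$ we have $q^{h/z}LT_0=I$ and
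\begin{equation}\label{module}
\nabla T_0=T'i^*,\qquad\theta_k\cdot T_0=T_k\quad(k\ge1),\qquad(P(D)+qD)\cdot T_0=0 .
\end{equation}
On $W$ we have
\begin{align}
L^W\nu|_{\tX_1}&=\sum_{e\ge0}\sum_{d\in\ZZ_{\ge0}}\frac{\varepsilon^dq^{e+2d}\,I_e}{d!\,z^d\,[1+h]_{e+d}\prod_{j\ge2}[1-\lambda_j]_d},\label{on tX}\\
L^W\nu|_{Z_1}&=\sum_{k\ge0}\frac{q^k\prod_{l=0}^{k-1}(1-lz)}{k!\,z^k\prod_{l=1}^kP(lz-1)}&&(\varepsilon=0),\label{on Z}\\
L^W\nu|_{X}&=\sum_{k\ge0}\frac{\prod_{l=0}^{k-1}P(-lz)}{k!\,(zq)^k}\prod_{l=0}^{k-1}\big(\tfrac12D-lz\big)\,J&&(\varepsilon=1),\label{on X}
\end{align}
where $J=\sum_{d\ge0}q^{2d}/\prod_{l=1}^dG(lz)$.
\end{proposition}

\begin{proof}
\emph{The local models.} First take $X=[\CC^r/\mu_n]$, with $\mu_n$ acting diagonally and $Z$ the origin. We work torus-equivariantly, so the $\delta_j$ are equivariant parameters. The groups of correspondences involved are free modules that embed in equivariant cohomology, and Theorem~\ref{toric} applies.

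The term $I_e$ has degree at most $\#(\ZZ\cap(0,e))-\sum_{0\le f<e}r_f$ in $z$. On the identity sector this gives $q^{-h/z}I=1+u/z+O(z^{-2})$. Over any sector of $X$, the series $q^{-h/z}I$ is a power of $q$ times $I_\sigma$, where $\sigma$ is the sector that supports $T_0$. By Theorem~\ref{toric} and Lemma~\ref{descendants}(2), $L^{-1}q^{-h/z}\theta_kI$ has no negative powers of $z$.

Let $k$ correspond to $(f,j)$, and consider the terms of $q^{-h/z}\theta_kI$. Those with $e<f$ vanish, because $P_e(h)\one_e=0$. The term with $e=f$ is $q^fh^j\one_f$. By the degree bound the terms with $e>f$ are $O(z^{-1})$, except when the component is internal, $k=\varrho$ and $e=1+f_-$. That term tends to \eqref{correction} as $z\to\infty$. Hence $q^{h/z}LT_k=\theta_kI$. Since $I$ satisfies \eqref{ODE} and $D\circ q^{h/z}L=q^{h/z}L\circ\nabla$, we obtain \eqref{module}.

For $W$, the coordinates have classes $w_jh+\delta_j$, $h+p$, $-h$ and $p-\lambda_j$ for $j\ge1$. Take $\sigma$ to be a component of $\nu$. A term of $I_\sigma$ has $h$-degree $e$ and $p$-degree $d$, where $d\in\ZZ_{\ge0}$ and $e\ge-d$. It vanishes at $z=\infty$ to order at least
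\[
\textstyle\sum_j\lceil w_je-a_j\rceil+\lceil e\rceil+\lceil-e\rceil+(2\varrho+2)d .
\]
For $(e,d)\ne(0,0)$ this is at least $1$, and it is at least $2$ if all $a_j$ vanish. So $L^W\nu=I_\sigma$, and restriction gives \eqref{on tX}--\eqref{on X}.

\emph{Naturality.} These identities involve only curves contracted in $X$, so they make sense when $X$ is not proper. They are compatible with pull-back along any representable map $X'\to X$ transverse to $Z$. Indeed, a contracted genus-zero curve with at most two markings that are twisted in $X$ maps to $X$ through a cyclic gerbe. So the moduli stacks for $X'$ are base changes along the map of rigidified inertia stacks. The associated cyclic cover of the curve has genus zero, so a bundle pulled back from the gerbe has $H^1=0$ and has $H^0$ equal to the invariants. The obstruction theories therefore differ by the tangent complex of $IX'\to IX$, and the virtual classes pull back~\cite{BF}.

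\emph{Vector bundles.} Suppose that $X$ is the total space of a graded vector bundle over $Z$. Take a component of $IZ$ on which the automorphism has order $n$. Choose a smooth variety $S$ over it such that pull-back to $S$ is injective on Chow groups, and the eigenbundles of each weight become sums of line bundles pulled back from products of projective spaces. Pulling $X$ back to $S\times B\mu_n$ reduces us to the equivariant local model. So the identities hold for $X$, and they hold equivariantly for rescaling the graded pieces.

\emph{The general case.} Choose $M\ge\max_jw_j$, and form the deformation $\cM'\to\mathbb A^1$ given locally by $s_j=t^{Mw_j+1}s_j''$. It has a $\CC^\times$-action and a weighted centre $Z\times\mathbb A^1$, in which $s_j''$ has weight $w_j$. Its fibre over $1$ is $X$. Its fibre over $0$ is the graded vector bundle associated to $N$, because no non-linear monomial in the $s''$ has the same $\CC^\times$-weight as one of the $s_j''$.

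By Lemma~\ref{basis}, the difference between the two sides of any of our identities has components in the equivariant Chow groups of $IZ\times\mathbb A^1$ and of $I\cM'$. Components of the first kind vanish, since they vanish over $0$. The identities hold away from the centre, where they reduce to the formula for the $J$-function of projective space. So a component of the second kind is $i_*\gamma$ for an equivariant class $\gamma$ on $IZ\times\mathbb A^1$. Restricting to $IZ\times0$ gives $e_N\gamma=0$. The equivariant class $e_N$ is not a zero divisor, so $\gamma=0$. Now restrict to the fibre over $1$.
\end{proof}

\subsection{Principal parts}
For $F=Z_1$ or $F=X$, put $\varphi_F=e^{\tau_F/z}A_F\nu$. Grade $A^\bullet(IF)((z))$ by codimension plus the power of $z$. The \emph{principal part} of $\log\varphi_F$ consists of its terms of degree at most $0$.

\begin{lemma}\label{principal}
\begin{enumerate}
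\item Let $F=Z_1$ and $\varepsilon=0$. Define $x(q)$ by $cx^\varrho(x+1)=-q$ and $x(0)=-1$. Then $U_F$ has scalar part $x$. Up to a scalar multiple of $1/z$, the principal part of $\log\varphi_F$ is
\[
\textstyle\sum_j\big(a_j-\frac12-\delta_j/z\big)\log(w_jx)-\frac12\log\big(-\mu(\varrho+(\varrho+1)x)\big).
\]
\item Let $F=X$ and $\varepsilon=1$. Define $y(q)$ by $G(y)=q^2$ and $y(0)=0$. Then $U_F$ has scalar part $2(y-1)$. Up to a scalar multiple of $1/z$, the principal part of $\log\varphi_F$ is $-\frac12\log G'(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both formulas hold at $q=0$, by the table of normal bundles. Write $\partial=q\,d/dq$. If $b=D\log\varphi$ is a power series in $z$, then for any polynomial $K$,
\begin{equation}\label{WKB}
K(D)\varphi/\varphi=K(b)+\tfrac z2K''(b)\,\partial b+O(z^2).
\end{equation}

(1) By \eqref{on Z}, $\varphi_F$ is annihilated by $(D+1)P(D)+qD$. Put $K(x)=cx^{\varrho+1}(x+1)$. In degree $0$ the equation says that the scalar part $x$ of $b$ satisfies $K(x)+qx=0$. In degree $1$ it says that
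\[
(K'+q)\,b_1+\frac Kx\Big(\sum_j\big(\delta_j-(a_j-\tfrac12)z\big)-\tfrac{\varrho+1}2z\Big)+\tfrac z2K''\partial x=0 .
\]
We have $(K'+q)\partial x=K$ and $x(K'+q)=cx^{\varrho+1}(\varrho+(\varrho+1)x)$. It follows that $b_1$ is $D$ applied to the stated expression.

(2) Away from $Z$, the series $\varphi_F$ is a constant multiple of $q^{-2/z}J$. So $D\log J$ is a power series in $z$. Since $G(D/2)J=q^2J$, formula \eqref{WKB} gives $D\log J=2y-\frac12D\log G'(y)+O(z^2)$. After division by $J$, the $k$th term of \eqref{on X} has degree at least $k\varrho$. So the terms with $k\ge1$ do not affect the principal part.
\end{proof}

\section{The Blow-Up Formula}

\subsection{Weights}
Give $z$, $q$ and $\log q$ the \emph{weights} $1$, $\varrho$ and $0$. The weight of a cycle in $\Hom(Y,Y')$ is the amount by which it shifts the grading ``codimension $+$ age $-\frac12\dim Y$''. Now consider a $k$-dimensional cycle in a theory, with markings in sectors $\sigma_1,\dots,\sigma_n$ of orbifolds $Y_1,\dots,Y_n$. We give it the weight
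\[
(1-g)(\dim X-3)+c_1(X)\cdot\beta+\sum_{j=1}^n\Big(1-\age\sigma_j+\tfrac12(\dim Y_j-\dim X)\Big)-k .
\]
By the virtual dimension formula, $\Omega^{\tX}_u$, $L$, $T_0$ and $q^eI_e$ have weight $0$, and $U$ has weight $1$. Weights add under insertion. Gluing adds a further $1$, and forgetting a marking subtracts $1$. So Definition~\ref{action} and \eqref{complement} respect weights. Hence if $\Theta$ is a summand of $\Omega$ via $A$, and all three have only terms of non-negative weight, then the same relation holds between their parts of weight zero.

Write $\Theta_1$, $A_1$ and $U_1$ for the objects that Theorem~\ref{localization} attaches to $\tX_1$.

\begin{lemma}\label{limit}
Up to terms of higher weight,
\[
(\Theta_1)_{g,n,\beta}=\mu^{g-1+n/2}(\Omega^{\tX}_u)_{g,n,\beta},\qquad U_1=U,\qquad A_1\nu=\mu^{-1/2}T_0 .
\]
\end{lemma}

\begin{proof}
On $\tX_1$ the twisting class in \eqref{twisted} is $\mu^{g-1+n/2}$ plus classes of positive codimension. The $(e,d)$ term of \eqref{on tX}, expanded at $z=0$, has weight at least $(2\varrho-1)d$. So up to higher weight, $\iota L^W\nu$ restricts to $\mu^{-1/2}q^{-h/z}I$, and therefore $\bt$ restricts to $\mu^{-1/2}u$. Solving the equation in Lemma~\ref{descendants}(3) order by order, we see that the class called $u$ there is $\mu^{-1/2}u$ plus terms of weight greater than $1$, and that $\bs$ has weight greater than $1$. This proves the first two claims. The third follows because $L^{-1}q^{-h/z}I=T_0$.
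\end{proof}

\subsection{A Riccati equation}
Let $F$ be $X$ or $Z$. Given $V\in\Hom(Y,Y)$ and $\upsilon\in\Hom(X,Y)[[z]]$, consider the equations
\begin{equation}\label{Riccati}
DR+bR=RV,\qquad R\upsilon=1
\end{equation}
for $R\in\Hom(Y,F)[[z]]$ and $b\in A^\bullet(IF)[[z]]$. Call a solution $(R_0,b_0)$ modulo $z$ \emph{simple} if the linearisation
\begin{equation}\label{linearisation}
(\dot R,\dot b)\longmapsto\big(\dot RV-b_0\dot R-\dot bR_0,\ \dot R\,\upsilon(0)\big)
\end{equation}
is bijective. A simple solution extends uniquely to a solution of \eqref{Riccati}. The coefficient of $z^k$ is obtained by applying the inverse of \eqref{linearisation} to a polynomial in the earlier coefficients and their derivatives.

\subsection{Proof of Theorem~\ref{main}}
Fix $\alpha$. If $\alpha=0$ take $F=X$ and $\varepsilon=1$. Otherwise take $F=Z_1$ and $\varepsilon=0$. By Theorem~\ref{localization}, $\Theta_F$ is a summand of $\Omega^W$ via $A_F$.

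\emph{Step 1: analytic continuation.}
The pair $R=(A_F\nu)^{-1}A_F$, $b=D\log\varphi_F$ solves \eqref{Riccati} for $(V,\upsilon)=(U_W,\nu)$. At $q=0$ this solution is simple, because the $H|_{F'}$ have distinct scalar parts and $\nu|_F=1$.

By Lemmas~\ref{basis} and~\ref{polynomial}, the finitely many coefficients of $U_W$ and $\nu$ are matrices over finite-dimensional subrings of $A^\bullet(IX)$ and $A^\bullet(IZ)$ that are closed under $i^*$ and $i_*$. So $(R_0,b_0)$ is an algebraic function of $q$, by the implicit function theorem. By the recursion, all coefficients of $R$ and $b$ lie in one finite extension of $\CC(q)$ and have their poles in one finite set.

The principal part of $\log\varphi_F$ is given by Lemma~\ref{principal}, and its other terms are primitives of algebraic functions. Using Corollary~\ref{elementary}, we conclude that every coefficient of $A_F$ and $\Theta_F$ is a polynomial in algebraic functions and their primitives. These coefficients converge near $q=0$ and continue along any path that avoids the finite set.

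As curves over the $q^{1/\ell}$-line, $cx^\varrho(x+1)=-q$ and $G(y)=q^2$ are irreducible, since each left-hand side has a simple root. So there is a loop in that line, based near $0$, which carries
\[
x\ \text{ to the root }\ \xi+O(\xi^2)\quad(\alpha=\xi),\qquad
y\ \text{ to the root }\ 1+O(q^2)\quad(\alpha=0).
\]
Write $A^\circ$, $\Theta^\circ$, $U^\circ$ and $\varphi^\circ$ for the continuations, expanded at $q=0$ in powers of $q^{1/\ell}$ and $\log q$. The scalar part $x^\circ$ of $U^\circ$ is $\alpha$ plus terms of weight greater than $1$.

By Lemma~\ref{polynomial}, $\Omega^W$ and $U_W$ are unchanged by the continuation. Being a summand is a family of polynomial identities. So $\Theta^\circ$ is a summand of $\Omega^W$ via $A^\circ$, and $DA^\circ=A^\circ U_W-U^\circ A^\circ$.

\emph{Step 2: the new summand lies in $\tX_1$.}
For any fixed component $F'$, the series $C_{F'}=A^\circ A_{F'}^\dagger$ satisfies
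\begin{equation}\label{intertwine}
DC_{F'}=C_{F'}U_{F'}-U^\circ C_{F'} .
\end{equation}
Its lowest non-zero coefficient in $z$, if there is one, intertwines $U_{F'}$ with $U^\circ$. That coefficient is therefore killed by a power of $U_{F'}-x^\circ$. For $F'\ne\tX_1$ this operator is invertible, since it equals $H|_{F'}$ at $q=0$. So $C_{F'}=0$. Put $C=C_{\tX_1}$. Then $A^\circ=CA_1$, and by Lemma~\ref{summands}(1), $\Theta^\circ$ is a summand of $\Theta_1$ via $C$.

\emph{Step 3: bounding the weights.}
By \eqref{intertwine}, the pair $R=(A^\circ\nu)^{-1}C$, $b=D\log\varphi^\circ$ solves \eqref{Riccati} for $(V,\upsilon)=(U_1,A_1\nu)$. Let $\omega$ be the weight of the restriction map from $X$ to $F$. It is $0$ if $\alpha=0$, and $\sum_j(\frac12-a_j)$ otherwise. We claim that $R$ has weight at least $\omega$ and that $b$ has weight at least $1$.

Work modulo $z$, and describe an element $R'$ of $\Hom(\tX,F)$ by the coordinates
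\[
(R'_0,\dots,R'_\varrho)=\big(R'T_0,\ R'T',\ R'UT',\ \dots,\ R'U^{\varrho-1}T'\big).
\]
These are coordinates by Lemma~\ref{basis} and \eqref{module}. Now ignore terms that raise the weight or lower the dimension of cycles. By \eqref{module} and Lemma~\ref{limit}, $U_1$ then acts by
\[
(R'_0,\dots,R'_\varrho)\longmapsto(R'_1,\dots,R'_\varrho,-qR'_1/c),
\]
where the first entry is pushed forward if $F=X$. Also $R'A_1\nu=\mu^{-1/2}R_0'$. This approximate system has the solution $R'=\mu^{1/2}(1,\alpha,\dots,\alpha^\varrho)$, $b'=\alpha$. The solution is simple, because $\alpha$ is a simple root of $c\alpha^{\varrho+1}+q\alpha$. The ignored terms are topologically nilpotent. So Newton's method gives a simple solution $(R',b')$ of the true system modulo $z$, with weights at least $\omega$ and $1$.

This solution is $(R,b)$ modulo $z$. Indeed, the difference is killed by the map \eqref{linearisation} formed with $R'$ in place of $R_0$ and $b(0)$ in place of $b_0$. With $x^\circ$ in place of $b(0)$, that map is a topologically nilpotent perturbation of a bijection, so it is bijective. It is $A^\bullet(IF)$-linear and $b(0)-x^\circ$ is nilpotent, so it is also bijective with $b(0)$. The recursion in powers of $z$ preserves the bounds on the weights, and the claim follows.

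Now consider the terms of $\log\varphi^\circ$ of positive degree. Those with a non-zero power of $q$ have non-negative weight, because $D\log\varphi^\circ$ has weight at least $1$. The others are constants of integration and multiples of $\log q$, and their weight is their degree, which is positive. The principal part is the continuation of the one in Lemma~\ref{principal}. We may discard the constant of integration in the scalar part of $\tau_F$, which affects neither $A^\circ$ nor $\Theta^\circ$. Up to positive weight, the principal part is then that of $\log(\pm\mu^{-1/2}\phi_\alpha)$, for some branch of $\log\xi$. By Remark~\ref{branches} we may ignore the sign and the branch.

If $\alpha=\xi$, the scalar part of $A^\circ(0)\nu$ has order $\xi^{-\omega}$. The scalar factor in $\Theta^\circ$ has order $\xi^{r(g-1+n/2)-c_1(N)\cdot d}$, which cancels the weight of $[\Mbar_{g,n}(Z,d)]^\vir$. If $\alpha=0$, both have order $1$. In either case $C$ and $\Theta^\circ$ have non-negative weight.

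\emph{Step 4: the part of weight zero.}
Let $\varphi$ and $\tau$ be obtained from $\varphi^\circ$ and the continuation of $\tau_F$ by dropping the terms of positive weight from $\log\varphi^\circ$. Let $C^0$ be the weight-zero part of $C$, and put $\Phi=e^{\tau/z}C^0$. By \eqref{intertwine} and Lemma~\ref{limit},
\[
D\circ\Phi=\Phi\circ\nabla,\qquad\Phi T_0=\mu^{1/2}\varphi .
\]
We claim that $\Phi=\Phi_\alpha$.

If $\alpha=\xi$, then \eqref{module} says that $\Phi T_0$ solves \eqref{ODE} and that $\Phi T_k=\theta_k\Phi T_0$. By Step 3, $\Phi T_0$ has the form \eqref{phi xi}. So it equals $\phi_\xi$.

If $\alpha=0$, put $f=\Phi T_0$ and $f'=\Phi T'$. These are Laurent series in $q^{-1/\ell}$ with coefficients in $A^\bullet(IX)$ and $A^\bullet(IZ)$, and $f-1$ has only negative powers of $q$. By \eqref{module},
\[
Df=i_*f',\qquad(\bar P(D)+q)f'+(P(0)/e_N)\,i^*f=0 .
\]
These equations determine $f$ and $f'$ recursively. They are solved by $f=\phi_0$ and $f'=D\phi/e_N$. Then \eqref{module} gives $\Phi T_k=\Phi_0T_k$, which proves the claim.

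Hence $\tau=\tau_\alpha$ and $C^0=A_\alpha$. In particular $\log\phi_\alpha$ has the stated form, $A_\alpha$ is a power series in $z$, and $A_\alpha A_\alpha^\dagger=1$. By Corollary~\ref{elementary}, the weight-zero part of $\Theta^\circ$ is $\cE\big(\mu^{-1/2}e^{\tau_\alpha/z}A_\alpha(0)1\big)$. By Lemma~\ref{limit}, this is a summand of $\mu^{g-1+n/2}\Omega^{\tX}_u$. Rescaling all classes by $\mu^{1-g-n/2}$ and all units by $\mu^{1/2}$ commutes with Definition~\ref{action}. So $\cE\big(e^{\tau_\alpha/z}A_\alpha(0)1\big)$ is a summand of $\Omega^{\tX}_u$ via $A_\alpha$.

\emph{Step 5: assembling the summands.}
The argument of Step 2 shows that $A_\alpha A_{\alpha'}^\dagger=0$ for $\alpha\ne\alpha'$. So $A=(A_\alpha)$ satisfies $AA^\dagger=1$, and the $B_{\alpha\alpha'}$ are power series. By Lemma~\ref{basis}, the source and target of $A$ are isomorphic, with an endomorphism algebra that is finite-dimensional modulo a nilpotent ideal. So $A$ is unitary. By Lemma~\ref{summands}(2),
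\begin{equation}\label{final}
\Omega^{\tX}_u=A^*\bigoplus_\alpha\cE\big(e^{\tau_\alpha/z}A_\alpha(0)1\big).
\end{equation}
By Lemma~\ref{kappa}, translation by $\bs_A$ turns the $\alpha$th summand into $\cE(\phi_\alpha)$. Writing out Definition~\ref{action} gives Theorem~\ref{main}.\qed

\subsection{Consequences}

\begin{remark}\label{all invariants}
The identity \eqref{final} retains the evaluation maps, so we may pass to homology and insert arbitrary cohomology classes. Descendants on $\tX$ are given by Lemma~\ref{descendants}(3), where $L$ is determined by Lemma~\ref{descendants}(2) and \eqref{module}. Invariants with no markings follow from the Divisor and Dilaton Equations. For $r=1$ and $X$ a variety, Tseng and You~\cite{TY} express the relative invariants of $(X,Z)$ as constant terms in $w_1$ of invariants of root stacks. So Theorem~\ref{main} also gives a graph sum for those.
\end{remark}

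\begin{corollary}\label{QH}
Let $Q$ be the Novikov variable of $X$, and let $t$ be a formal point of $H^{\mathrm{even}}(I\tX)$. There is an invertible formal change of variables $t\mapsto(\sigma_\alpha(t))$, with $\sigma_\alpha\equiv\tau_\alpha$ modulo $(Q,t)$, and an isomorphism of algebras over $\CC[q^{\pm1/\ell}][[Q,t]]$
\[
QH^{\mathrm{even}}_{u+t}(\tX)\cong QH^{\mathrm{even}}_{\sigma_0(t)}(X)\oplus\bigoplus_\xi QH^{\mathrm{even}}_{\sigma_\xi(t)}(Z).
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{main}, the cubic form $(\gamma_1\star\gamma_2,\gamma_3)$ of $\tX$ is a sum over trees. In each tree the paths between the three legs meet at a unique vertex. Sum over the branches at that vertex. The result is a sum over $\alpha$ of correlators of $\cE(\phi_\alpha)$, with three insertions congruent to $A_\alpha\gamma_k$ modulo $(Q,t)$ and any number of copies of an insertion congruent to $A_\alpha t$ modulo $(Q,t^2)$.

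Absorb the principal part of $\log\phi_\alpha$ into the Novikov variables and a rescaling. By Lemmas~\ref{kappa} and~\ref{descendants}(3), these correlators are then three-point descendant functions of $F_\alpha$. The remaining insertions that do not vanish at $Q=t=0$ lower dimension, so all sums are finite at each order.

Now apply Lemma~\ref{descendants}(3) with the base replaced by a point. Modulo $(Q,t)$, the equation $\bs(0)=0$ has the solution $\sigma_\alpha=\tau_\alpha$, and its linearisation there is $(A_\alpha(0)1)\,d\sigma_\alpha=A_\alpha(0)\,dt$. So it defines an invertible change of variables. On $\Mbar_{0,3+m}$ only the linear term of $\bs$ contributes, and we obtain
\[
(\gamma_1\star\gamma_2,\gamma_3)=\sum_\alpha\big(M_\alpha\gamma_1\star M_\alpha\gamma_2\star M_\alpha\gamma_3,\ \epsilon_\alpha\big).
\]
Here the products on the right are taken at $\sigma_\alpha$, the classes $\epsilon_\alpha$ are invertible, and $(M_\alpha)\equiv A(0)$ is a linear isomorphism. A commutative Frobenius algebra is determined by its cubic form: it is the algebra of those endomorphisms that can be moved from one argument to another. The result follows.
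\end{proof}

\begin{corollary}\label{pushforward}
Let $X$ be a variety, let $g\le1$ and let $\beta\ne0$. Suppose that $c_1(N)\cdot C\ge g$ for every irreducible curve $C\subset Z$ of geometric genus at most $g$. Then for any weights,
\[
\Omega_{g,n,\beta}(1,\dots,1)=[\Mbar_{g,n}(X,\beta)]^\vir+\text{terms with negative powers of }q .
\]
\end{corollary}

\begin{proof}
Since $A_\alpha$ has weight $0$ and $B_{\alpha\alpha'}$ has weight $-1$, each edge contributes at most $\xi^{-1}$. A leg on a $Z$-vertex, or an edge from a $Z$-vertex to an $X$-vertex, contributes a further $\xi^{-r/2}$. Consider a maximal connected union of $Z$-vertices, of arithmetic genus $g'$ and degree $d'$, which meets $k$ edges. Together with those edges it contributes at most
\begin{equation}\label{cluster}
\xi^{\,r(g'-1)-c_1(N)\cdot d'-k}.
\end{equation}
Under our hypotheses the exponent is negative. Only the leading term of the graph with a single $X$-vertex remains.
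\end{proof}

\section{Examples}\label{examples}

We end by testing Theorem~\ref{main} against two numbers that can be found independently. In both examples $Z$ is a point, the genus is zero, and the insertions are point classes. A $Z$-vertex then carries no legs and meets at least three edges. By \eqref{cluster} it does not contribute to the coefficients below. We write $[k]$ for the insertion $\psi^k\pt$.

\begin{example}
Take $X=\PP^1$ and $w_1=2$, so that $\tX=\PP(1,2)$. Then
\[
\phi_0=1-\big(q^{-1}+3zq^{-2}+\cdots\big)\pt,\qquad
A_0\one_{1/2}=q^{-1/2}\big(1+2zq^{-1}+\cdots\big)\pt .
\]
Since $(\one_{1/2},\one_{1/2})=\frac12$, we find $B_{00}=q^{-2}\pt+\cdots$. In degree $\beta=4$ the coefficient of $q^{-2}$ has no insertions of $u$, and
\[
\langle[4]\rangle^{\tX}=\tfrac12\langle[4][1][1]\rangle_4-3\langle[4][2]\rangle_4+\langle[4][0]\rangle_3\langle[0]\rangle_1
=\tfrac12\cdot\tfrac14-\tfrac3{16}+\tfrac1{12}=\tfrac1{48}.
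\]
This agrees with the coefficient $1/(2!\,4!)$ in the $J$-function of $\PP(1,2)$.
\end{example}

\begin{example}
Let $X$ be a surface and take the weights $(2,3)$. The coefficient of $q^{-1}$ is the virtual count of curves with a cusp at $Z$ whose tangent direction is prescribed. To leading order $\phi_0=1-2z^2q^{-1}\pt$, and $A_0$ sends $\one_{1/3}$, $\one_{1/2}$ and $\one_{2/3}$ to $q^{-1/3}\pt$, $-zq^{-1/2}\pt$ and $z^2q^{-2/3}\pt$. So
\[
A_0(z)A_0(z')^t=1+q^{-1}\big({-2}z^2-2z'^2+3z^2+3z'^2+2zz'\big)\pt+\cdots,
\]
and $B_{00}=q^{-1}(z+z')\pt+\cdots$. The count of such rational curves through $n$ further points is therefore
\[
2\big\langle[3][0]^n\big\rangle_\beta-\sum_{\beta_1+\beta_2=\beta}\ \sum_{k=0}^n\binom nk\big\langle[1][0]^k\big\rangle_{\beta_1}\big\langle[0]^{n-k+1}\big\rangle_{\beta_2}.
\]
For plane conics this is $2\cdot\frac12-1=0$. For plane cubics it is $2\cdot3-(1+4)=1$. This is as expected, since the cusp imposes five linear conditions on a cubic and the points impose four more.
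\end{example}

\begin{thebibliography}{CCIT15}
\bibitem[AGV08]{AGV} D.~Abramovich, T.~Graber and A.~Vistoli, Gromov--Witten theory of Deligne--Mumford stacks, \emph{Amer. J. Math.} 130 (2008).
\bibitem[AO23]{AO} V.~Arena and S.~Obinna, The integral Chow ring of weighted blow-ups, preprint, 2023.
\bibitem[AS20]{AS} P.~Acosta and M.~Shoemaker, Gromov--Witten theory of toric birational transformations, \emph{Int. Math. Res. Not.} (2020).
\bibitem[AV02]{AV} D.~Abramovich and A.~Vistoli, Compactifying the space of stable maps, \emph{J. Amer. Math. Soc.} 15 (2002).
\bibitem[BF97]{BF} K.~Behrend and B.~Fantechi, The intrinsic normal cone, \emph{Invent. Math.} 128 (1997).
\bibitem[BR19]{BR} D.~Bergh and D.~Rydh, Functorial destackification and weak factorization of orbifolds, arXiv:1905.00872.
\bibitem[CCIT15]{CCIT} T.~Coates, A.~Corti, H.~Iritani and H.-H.~Tseng, A mirror theorem for toric stacks, \emph{Compos. Math.} 151 (2015).
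\bibitem[CDW20]{CDW} B.~Chen, C.-Y.~Du and R.~Wang, Orbifold Gromov--Witten theory of weighted blowups, \emph{Sci. China Math.} 63 (2020).
\bibitem[CFK26]{CK} I.~Ciocan-Fontanine and Y.~Koto, A mirror theorem for partial flag bundles, arXiv:2602.09602.
\bibitem[CG07]{CG} T.~Coates and A.~Givental, Quantum Riemann--Roch, Lefschetz and Serre, \emph{Ann. of Math.} 165 (2007).
\bibitem[CGL21]{CGL} H.-L.~Chang, S.~Guo and J.~Li, Polynomial structure of Gromov--Witten potential of quintic 3-folds, \emph{Ann. of Math.} 194 (2021).
\bibitem[CGT24]{CGT} T.~Coates, A.~Givental and H.-H.~Tseng, Virasoro constraints for toric bundles, \emph{Forum Math. Pi} 12 (2024).
\bibitem[CKK25]{CKK} L.~Cavenaghi, L.~Katzarkov and M.~Kontsevich, Atoms meet symbols, preprint, 2025.
\bibitem[CLS21]{CLS} T.~Coates, W.~Lutz and Q.~Shafi, The Abelian/non-Abelian Correspondence and Gromov--Witten invariants of blow-ups, arXiv:2108.10922.
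\bibitem[Fan17]{Fan} H.~Fan, Chern classes and Gromov--Witten theory of projective bundles, arXiv:1705.07421.
\bibitem[Giv01]{Giv01} A.~Givental, Gromov--Witten invariants and quantization of quadratic Hamiltonians, \emph{Mosc. Math. J.} 1 (2001).
\bibitem[Giv04]{Giv04} A.~Givental, Symplectic geometry of Frobenius structures, in \emph{Frobenius manifolds}, Vieweg, 2004.
\bibitem[GP99]{GP} T.~Graber and R.~Pandharipande, Localization of virtual classes, \emph{Invent. Math.} 135 (1999).
\bibitem[Iri20]{Ir20} H.~Iritani, Global mirrors and discrepant transformations for toric Deligne--Mumford stacks, \emph{SIGMA} 16 (2020).
\bibitem[Iri23]{Ir23} H.~Iritani, Quantum cohomology of blowups, arXiv:2307.13555.
\bibitem[JPPZ20]{JPPZ} F.~Janda, R.~Pandharipande, A.~Pixton and D.~Zvonkine, Double ramification cycles with target varieties, \emph{J. Topol.} 13 (2020).
\bibitem[Lai09]{Lai} H.-H.~Lai, Gromov--Witten invariants of blow-ups along submanifolds with convex normal bundles, \emph{Geom. Topol.} 13 (2009).
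\bibitem[LY26]{LY} S.~Lee and S.~Yun, Blow-up formulas of Gromov--Witten invariants and virtual cycles under positivity conditions, arXiv:2609.14553.
\bibitem[MP06]{MP} D.~Maulik and R.~Pandharipande, A topological view of Gromov--Witten theory, \emph{Topology} 45 (2006).
\bibitem[Ope26]{OAI} OpenAI, Virasoro constraints under projectivization, preprint, 2026, github.com/openai/math.
\bibitem[PPZ15]{PPZ} R.~Pandharipande, A.~Pixton and D.~Zvonkine, Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem[QR]{QR} M.~H.~Quek and D.~Rydh, Weighted blow-ups, preprint.
\bibitem[Tse10]{Tseng} H.-H.~Tseng, Orbifold quantum Riemann--Roch, Lefschetz and Serre, \emph{Geom. Topol.} 14 (2010).
\bibitem[TY20]{TY} H.-H.~Tseng and F.~You, Higher genus relative and orbifold Gromov--Witten invariants, \emph{Geom. Topol.} 24 (2020).
\end{thebibliography}

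\end{document}
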